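\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problem}[equation]{Problem}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{tablesymb}[equation]{Table of Symbols}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bP}{\mathbf{P}_{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
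\newcommand{\ep}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\reg}{reg}

\title{$p$-adic periods are values of $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every complex period is a value of a $G$-function. We prove the same for Andr\'e's $p$-adic periods of smooth projective varieties, which include the entries of crystalline Frobenius matrices, and for iterated Coleman integrals on curves with good reduction. For multiple polylogarithms we prove more: each value of their $p$-adic continuation at algebraic points is a finite $\QQ$-linear combination of convergent multiple polylogarithm series of the same weight. For a multiple zeta value, one such combination converges to the real value in $\CC$ and to the $p$-adic value in $\CC_p$.
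\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical background}
Let $p$ be a prime number, and fix embeddings of $\oQ$ into $\CC$ and $\CC_p$. A series $F=\sum a_jt^j\in\oQ[\![t]\!]$ is a \emph{$G$-function} if it satisfies a nonzero linear differential equation over $\oQ(t)$, and if the conjugates of $a_j$ and the least common denominator of $a_0,\dots,a_j$ grow at most exponentially. The complex values of $G$-functions were studied by Fischler and Rivoal \cite{FR14}. Fres\'an observed that they include all complex periods, as a consequence of Ayoub's presentation of periods by integrals over cubes (see \cite{Ay15} and \cite[Sec.~2.2]{An25}).

On the $p$-adic side there are three standard families of periods. Let $K\subset\oQ$ be a number field, let $V:=\{\alpha\in K: |\alpha|_p\le1\}$, and let $k$ be the residue field of $V$.
\begin{enumerate}
\item[(I)] Let $Y$ be a smooth projective $V$-scheme. By \cite{BO83}, the crystalline class of an algebraic cycle on $Y_k$ has coordinates in a $K$-basis of $H^*_{\dR}(Y_K/K)$. Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF25} call these numbers \emph{Andr\'e's $p$-adic periods}. The graph of Frobenius gives the entries of the crystalline Frobenius matrix.
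\item[(II)] Let $X$ be the complement of a nonempty finite set of disjoint sections in a smooth projective curve over $V$. We have the iterated Coleman integrals of regular one-forms on $X_K$ between points of $X(V)$.
\item[(III)] We have the $p$-adic iterated integrals of the forms $dz/(z-s)$, $s\in\oQ$, between points of $\PP^1(\oQ)$, with no condition on reduction (see Sec.~\ref{S:transport}). These are the values of $p$-adic multiple polylogarithms at algebraic points.
\end{enumerate}

\begin{problem}\label{P:G}
Is each of these numbers the value of a $G$-function at an algebraic point of its $p$-adic disc of convergence?
\end{problem}

The $G$-function method \cite{An95, Pa25} relates $p$-adic values of $G$-functions to the \emph{quotient} of the period matrices of two fibres in one residue disc of a family. This answers Problem~\ref{P:G} when the disc contains a fibre with algebraic periods, such as a canonical lift. In general no such fibre is available, and the variety may admit no deformation at all.

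For multiple zeta values (MZV's) one can ask for more. Let $\bk=(k_1,\dots,k_r)$ be a tuple of positive integers, called an \emph{index} of \emph{weight} $k_1+\cdots+k_r$. For $\bc\in(\oQ^{\times})^r$ we consider the multiple polylogarithm series
\begin{equation}\label{E:L}
L(\bk;\bc):=\sum_{m_1,\dots,m_r\ge1}\frac{c_1^{m_1}\cdots c_r^{m_r}}{m_1^{k_1}(m_1+m_2)^{k_2}\cdots(m_1+\cdots+m_r)^{k_r}} .
\end{equation}
It converges at every place where all $|c_i|<1$. If $\bk$ is \emph{admissible}, that is, $k_r\ge2$, then the real MZV is $\zeta(\bk):=L(\bk;1,\dots,1)$. This series diverges $p$-adically, and Furusho \cite{F04} defined the $p$-adic MZV $\zeta_p(\bk)$ by Coleman integration.

Deligne and Goncharov \cite[5.28]{DG05} asked for $p$-adic expressions of $p$-adic MZV's comparable with the real series. Explicit formulas were found by \"Unver \cite{U17}, Jarossay \cite{J16} and Furusho--Jarossay \cite{FJ25}. They involve limits or infinite combinations of multiple harmonic sums. We take the question in its most literal form.

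\begin{problem}\label{P:DG}
Is $\zeta_p(\bk)$ a finite $\QQ$-linear combination of $p$-adically convergent series \eqref{E:L}?
\end{problem}

In depth one this follows quickly from the distribution relation of \cite{Co82}. In this paper we answer both problems affirmatively, for every $p$.

\subsection{The main results}
We define a linear form $\int$ on $\oQ[x_1,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}]$ by integrating each $x_i$ from $0$ to $1$ and taking the constant term in each $y_j$. We write $\|f\|$ for the largest $p$-adic absolute value of a coefficient of $f$.

\begin{definition}\label{D:P}
Let $\bP\subset\CC_p$ be the set of all numbers
\[
\int\frac{g}{1-f}:=\sum_{j\ge0}\int gf^j,
\]
where $a,b\ge0$ are arbitrary and $f,g\in\oQ[x_1,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}]$ satisfy $\|f\|<1$.
\end{definition}

\begin{theorem}\label{T:main}
The following hold.
\begin{enumerate}
\item All numbers of the families {\rm(I)}, {\rm(II)} and {\rm(III)} lie in $\bP$.
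\item For every $\xi\in\bP$ and every $R>1$, there is a $G$-function $F$ whose $p$-adic radius of convergence is at least $R$ and for which $F(1)=\xi$ in $\CC_p$.
\end{enumerate}
\end{theorem}

The closest earlier work is Ayoub's algebra of abstract $p$-adic periods \cite{Ay20}. It is built from rigid analytic motives, and the use of a cube times a torus as a $p$-adic domain of integration comes from there. Its relation with Andr\'e's $p$-adic periods is left open in \cite[Sec.~1.5]{AF25}. Theorem~\ref{T:main}(1) provides such integral representations at the level of numbers, with rational integrands. Its proof uses no motives, and we do not compare the two motivic algebras.

Let $\cL_n\subset\CC_p$ be the $\QQ$-span of the iterated integrals (III) of length $n$, taken with the branch $\Log p=0$. Let $\cC_n\subset\cL_n$ be the $\QQ$-span of the $p$-adic sums of the series \eqref{E:L} of weight $n$ with all $|c_i|_p<1$. We put $\cL_0=\cC_0=\QQ$. Our second theorem says that $p$-adic continuation produces no new numbers.

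\begin{theorem}\label{T:conv}
For every $n\ge0$ we have $\cL_n=\cC_n$.
\end{theorem}

For MZV's, a single expression serves at both places.

\begin{theorem}\label{T:mzv}
Let $\bk$ be an admissible index of weight $n$. There are finitely many $\alpha_i\in\QQ$, indices $\bk_i$ of weight $n$, and tuples $\bc_i$ of elements $c\in\QQ(\mu_{2p})$ with $|c|_\infty<1$ and $|c|_p<1$, such that
\[
\sum_i\alpha_iL(\bk_i;\bc_i)=\zeta(\bk)\ \text{ in }\CC
\qquad\text{and}\qquad
\sum_i\alpha_iL(\bk_i;\bc_i)=\zeta_p(\bk)\ \text{ in }\CC_p .
\]
\end{theorem}

The expression is produced by an explicit recursion. Deligne and Goncharov also wished for expressions from which the harmonic product formula is evident. We do not address that part of their question, for which see \cite{J16}.

\subsection{Ideas of the proofs}
The key to Theorem~\ref{T:conv} is that, modulo convergent series and products, an iterated integral does not change when its poles move inside a disc which avoids the end points. We prove this by an isomonodromic deformation that contracts the disc to a point. We then use division points. If $s$ is a unit and $q$ is a suitable power of $p$, then $s^q$ and all its $q$-th roots lie in the residue disc of $s$. The distribution relation therefore shows that the class of an integral of length $n$ equals $q^n$ times itself.

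In positive characteristic, Chang, Chen and Mishiba \cite[Thm.~4.2.1]{CCM22} used division points of $t$-modules to express Carlitz multiple star polylogarithms through series converging at two places. Theorems~\ref{T:conv} and~\ref{T:mzv} are counterparts of their result in characteristic zero.

For (I) and (II), we lift maps between special fibres to the henselization along $p$, so that all integrands remain algebraic. A residue formula of the kind used by Denef and Lipshitz \cite{DL87} then makes them rational.

\subsection{Organization of this paper}
Section~\ref{Sec:prelim} recalls $p$-adic parallel transport and sets up an algebra of convergent series. Section~\ref{Sec:trick} contains the contraction of discs. In Section~\ref{Sec:key} we prove Theorems~\ref{T:mzv} and~\ref{T:conv}. In Section~\ref{Sec:main} we prove Theorem~\ref{T:main}, and we close with an example and a conjecture.

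\section{Preliminaries}\label{Sec:prelim}

\subsection{Notations}
\begin{tablesymb}
The following notation is in force throughout.

\medskip
\begin{tabular}{lcl}
$|\cdot|_\infty$, $|\cdot|_p$ &$=$& the absolute values of $\CC$ and $\CC_p$.\\
$\Log$ &$=$& the $p$-adic logarithm with $\Log p=0$.\\
$K$, $V$, $k$ &$=$& a number field, its valuation ring for $|\cdot|_p$, its residue field.\\
$\pi$, $\widehat K$ &$=$& a uniformizer of $V$, the completion of $K$.\\
$A^h$, $\widehat A$ &$=$& the henselization and completion of a $V$-algebra $A$ along $\pi$.\\
$A^\dagger$ &$=$& the weak completion of $A\otimes_V\widehat V$ (see \cite{MW68}).
\end{tabular}
\end{tablesymb}

We often use formal series in finitely many non-commuting variables $e_s$. The \emph{degree} of a term is its degree in these variables. Analytic properties of such a series are understood coefficient by coefficient.

\subsection{$p$-adic parallel transport}\label{S:transport}
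Let $U$ be a connected open subset of the Berkovich projective line over $\CC_p$. It is simply connected. Let $\Omega$ be a series with no term of degree $0$ whose coefficients are analytic one-forms on $U$. The truncations of $dY=\Omega Y$ are unipotent connections. Berkovich's extension \cite[Sec.~9.4]{Bk07} of Coleman's theory \cite{Co82} attaches to $x,y\in U(\CC_p)$ a parallel transport $T_\Omega(x,y)$. It is compatible with substitutions in the variables $e_s$ and has the following properties.
\begin{enumerate}
\item[(T1)] $T_\Omega(y,y')\,T_\Omega(x,y)=T_\Omega(x,y')$.
\item[(T2)] $T_{\phi^*\Omega}(x,y)=T_\Omega(\phi(x),\phi(y))$ for every analytic map $\phi$.
\item[(T3)] If $\Theta$ is invertible and analytic on $U$ and $d\Theta=\Omega\Theta-\Theta\widetilde\Omega$, then
\[T_\Omega(x,y)=\Theta(y)\,T_{\widetilde\Omega}(x,y)\,\Theta(x)^{-1}.\]
\item[(T4)] $T_{e\,dz/z}(x,y)=\exp(e\Log(y/x))$.
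\end{enumerate}

We also allow an end point $x$ to be a simple pole of $\Omega$, say with residue $R$. Given a local parameter $t_x$, there is a unique series $H$, analytic near $x$, with $H(x)=1$ and $dH=\Omega H-HR\,dt_x/t_x$. We put
\[T_\Omega(x,x'):=H(x')\exp(R\Log t_x(x'))\]
for $x'$ near $x$, and extend the definition by (T1). By the uniqueness of $H$, property (T3) still holds when $\Theta$ is analytic at the end points. Property (T2) still holds when $t_{\phi(x)}\circ\phi$ has leading coefficient $1$ as a series in $t_x$, and likewise at $y$. A leading coefficient $\alpha$ introduces a factor $\exp(\pm R\Log\alpha)$. The same formalism applies over $\CC$ along a given path.

Unless stated otherwise we use $t_x=z-x$ and $t_\infty=1/z$. For a finite set $S\subset\oQ$ we put
\[
\Omega_S:=\sum_{s\in S}\frac{e_s\,dz}{z-s},\qquad
T_{\Omega_S}(x,y)=\sum_{n\ge0}\ \sum_{s_1,\dots,s_n\in S}I(x;s_1,\dots,s_n;y)_p\;e_{s_n}\cdots e_{s_1}.
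\]
The coefficients with $x,y\in\PP^1(\oQ)$ form the family (III). For admissible $\bk$ we have, by \cite{F04},
\begin{equation}\label{E:zetap}
\zeta_p(\bk)=(-1)^rI(0;1,0^{k_1-1},\dots,1,0^{k_r-1};1)_p ,
\end{equation}
where $0^m$ denotes $m$ zeros. The complex integral along $[0,1]$ gives $\zeta(\bk)$ in the same way.

\subsection{Convergent series and shuffle relations}\label{S:words}
Let $\fh$ be the $\QQ$-span of the words in the alphabet $\{0\}\cup\{s\in\oQ:|s|_p>1\}$. We grade it by length and give it the shuffle product. Let $\fh^0$ be the subalgebra spanned by the words that do not begin with $0$. Then $\fh$ is the polynomial ring over $\fh^0$ in the one-letter word $(0)$. We let $\reg\colon\fh\to\fh^0$ be the $\fh^0$-algebra homomorphism killing this word.

Let $\ep$ and $\ell$ be variables with $d\ell/d\ep=1/\ep$. For a word $w$ we define $I_w\in\oQ[\![\ep]\!][\ell]$ recursively. We put $I_\emptyset:=1$, and we let $I_{ws}$ be the primitive of $I_w/(\ep-s)$ whose coefficient of $\ep^0\ell^0$ is zero. The map $w\mapsto I_w$ is an algebra homomorphism, and
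\[
I_w=(-1)^rL(\bk;\ep\bc)\qquad\text{for }w=(c_1^{-1},0^{k_1-1},\dots,c_r^{-1},0^{k_r-1}).
\]
By the \emph{value at $\ep=1$} we mean the $p$-adic value at $(\ep,\ell)=(1,0)$. For $w\in\fh^0$ this value of $I_w$ is $I(w)_p:=I(0;w;1)_p$. Thus $\cC_n=I(\fh^0_n)_p$, and
\begin{equation}\label{E:prod}
\cC_m\cC_n\subset\cC_{m+n}.
\end{equation}

We put $\fr:=\fh^0\otimes\fh$, graded by total length, and we say that $v\otimes w$ \emph{represents} the function $I(v)_p\,I_w$. The following operations on functions can be carried out in $\fr$.
\begin{enumerate}
\item[(O1)] Multiplication.
\item[(O2)] Division by $\ep-s$ followed by the normalized primitive: $v\otimes w\mapsto v\otimes ws$.
\item[(O3)] Taking the value at $\ep=1$: $v\otimes w\mapsto(v\cdot\reg w)\otimes1$.
\end{enumerate}
Operation (O2) raises the grading by one, and the other two respect it.

\section{A trick on contracting discs}\label{Sec:trick}

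In this section we remove all poles outside the unit disc by a gauge transformation whose values are convergent series.

\subsection{The crucial result}

\begin{theorem}\label{T:gauge}
Let $S=S'\sqcup S''\subset\oQ$ be a finite set with $S''\neq\emptyset$, where $|a|_p\le1$ for $a\in S'$ and $|b|_p>1$ for $b\in S''$. Put $\rho:=\min_{b\in S''}|b|_p$. There is a series $\Theta(z)$, analytic on $|z|_p<\rho$, with degree $0$ part equal to $1$ and with $\Theta(0)=1$, such that the following hold.
\begin{enumerate}
\item We have $d\Theta=\Omega_S\Theta-\Theta\widetilde\Omega$, where
\[
\widetilde\Omega=\sum_{a\in S'}\frac{\tilde e_a\,dz}{z-a},\qquad \tilde e_a=\Theta(a)^{-1}e_a\Theta(a).
\]
\item For $x\in\oQ$ with $|x|_p\le1$, the coefficients of $\Theta(x)$ in degree $n$ lie in $\cC_n$.
\end{enumerate}
\end{theorem}

We also need a complex companion. If no letter of $w\in\fh^0$ lies in $(0,1]$, we write $I(w)_\infty$ for its complex iterated integral along $[0,1]$.

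\begin{proposition}\label{P:complex}
Suppose moreover that $S'=\{0,1\}$ and that no element of $S''$ is real. There is a series $\Gamma$, whose coefficients in degree $n$ lie in $\fh^0_n$ and involve only letters from $\{0\}\cup S''$, such that the following hold.
\begin{enumerate}
\item $I(\Gamma)_p=\Theta(1)$.
\item $I(\Gamma)_\infty=\Theta_\infty(1)$ for an invertible series $\Theta_\infty(z)$ which is holomorphic near $[0,1]$, has $\Theta_\infty(0)=1$, and satisfies the identity in Theorem~{\rm\ref{T:gauge}(1)}.
\end{enumerate}
\end{proposition}

\subsection{Proofs of Theorem~\ref{T:gauge} and Proposition~\ref{P:complex}}
Below, $a$ runs over $S'$ and $b$ over $S''$. We move each $b$ to $b/\ep$ and let the residues evolve by the following form of Schlesinger's equations:
\begin{equation}\label{E:Schl}
\frac{dE_a}{d\ep}=\sum_b\frac{a}{\ep a-b}[E_b,E_a],\qquad
\frac{dE_b}{d\ep}=\sum_a\Bigl(\frac{a}{\ep a-b}-\frac1\ep\Bigr)[E_a,E_b].
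\end{equation}
We require $E_s$ to have no term of degree $0$ and to take the value $e_s$ at $\ep=1$. The right hand sides in degree $n$ involve only terms of lower degree. Also, $a/(\ep a-b)$ is either zero or $1/(\ep-b/a)$ with $|b/a|_p>1$. Hence (O1)--(O3) solve \eqref{E:Schl} degree by degree, and the coefficients of $E_s$ in degree $n$ are represented by elements of $\fr_{n-1}$.

For any $\QQ$-algebra $\Lambda$, the derivation $d/d\ep$ is a bijection
\begin{equation}\label{E:bij}
\ep\Lambda[\![\ep]\!][\ell]\longrightarrow\Lambda[\![\ep]\!][\ell].
\end{equation}
The first equation in \eqref{E:Schl} has no pole at $\ep=0$. Therefore $E_a\equiv\tilde e_a\pmod\ep$ for a series $\tilde e_a$ with constant coefficients. We put
\[
M:=\sum_a\frac{E_a}{z-a}+\sum_b\frac{\ep E_b}{\ep z-b},\qquad
N:=\sum_b\frac{zE_b}{\ep z-b},\qquad
\widetilde M:=\sum_a\frac{\tilde e_a}{z-a}.
\]
The second sum in $M$ commutes with $N$, and
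\[
\frac{z}{(\ep z-b)(z-a)}=\frac{a}{\ep a-b}\cdot\frac1{z-a}-\Bigl(\frac{a}{\ep a-b}-\frac1\ep\Bigr)\frac{\ep}{\ep z-b}.
\]
Thus \eqref{E:Schl} gives
\begin{equation}\label{E:flat}
\partial_\ep M-\partial_zN=\sum_a\frac{dE_a/d\ep}{z-a}+\sum_b\frac{\ep\,dE_b/d\ep}{\ep z-b}=[N,M].
\end{equation}

By \eqref{E:bij} with $\Lambda=\CC_p[z]$, there is a unique series $\Theta(z,\ep)$ with
\begin{equation}\label{E:Theta}
\partial_\ep\Theta=N\Theta,\qquad\Theta\equiv1\pmod\ep .
\end{equation}
We put $\Delta:=\partial_z\Theta-M\Theta+\Theta\widetilde M$. Then $\Delta\equiv0\pmod\ep$, and by \eqref{E:flat},
\[
\partial_\ep\Delta=N\partial_z\Theta+(\partial_zN-\partial_\ep M-MN)\Theta+N\Theta\widetilde M=N\Delta .
\]
Since $N$ has no term of degree $0$, induction on the degree and \eqref{E:bij} give $\Delta=0$.

Next we check convergence. Fix $1\le r<\rho$. Let $\mathcal T$ be the ring of power series in $z,\ep$ that converge on $|z|_p\le r$, $|\ep|_p\le r'$ for some $r'>1$. It contains each $1/(\ep z-b)$, and $\mathcal T[\ell]$ contains the coefficients of the $E_s$. As $|1/j|_p\le j$, the ring $\mathcal T[\ell]$ is stable under the inverse of \eqref{E:bij}. So it contains the coefficients of $\Theta(z,\ep)$.

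Let $\Theta(z)$ be the value of $\Theta(z,\ep)$ at $\ep=1$. It is analytic on $|z|_p<\rho$, and $\Theta(0)=1$ because $N$ vanishes at $z=0$. The identity $\Delta=0$ becomes the differential equation in (1), and its residue at $z=a$ is the stated formula for $\tilde e_a$. For an algebraic $x\ne0$ with $|x|_p\le1$ we have $N|_{z=x}=\sum_bE_b/(\ep-b/x)$. Hence (O1) and (O2) solve \eqref{E:Theta} at $z=x$, with coefficients of degree $n$ in $\fr_n$. Applying (O3) proves (2), and Theorem~\ref{T:gauge} follows.

In the situation of Proposition~\ref{P:complex}, let $\Gamma$ be the series over $\fh^0$ that this procedure yields for $x=1$. Only the letters $0$ and $b$ occur, and (1) holds by construction. Now let $v\otimes w$ represent instead the product of $I(v)_\infty$ and the complex continuation of $I_w$ along $(0,1]$, with $\ell=\log\ep$. The operations (O1)--(O3) keep their meaning. So the same elements of $\fr$ represent a complex solution of \eqref{E:Schl} on $(0,1]$ with $E_s(1)=e_s$. As $\ep\to0$, its coefficients grow at most like powers of $|\log\ep|$, and each $E_a$ has a limit $\tilde e_a$.

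Choose a bounded convex neighbourhood of $[0,1]$ whose closure avoids $S''$. For $z$ in it, we solve $\partial_\ep\Theta_\infty=N\Theta_\infty$ by integrating from $\ep=0$ with initial value $1$. The solution is holomorphic in $z$, and its value at $z=\ep=1$ is $I(\Gamma)_\infty$. The corresponding $\Delta$ tends to $0$ with $\ep$ and satisfies $\partial_\ep\Delta=N\Delta$. Hence it vanishes, which proves (2). \qed

\section{The key identity}\label{Sec:key}

\subsection{A formula for the associator}
Let $\Phi_p(e_0,e_1)$ be the $p$-adic transport of $\Omega_{\{0,1\}}$ from $0$ to $1$, and let $\Phi_\infty(e_0,e_1)$ be the complex transport along $[0,1]$. Here we use the local parameters $z$ and $1-z$. This choice does not affect $\Phi_p$, since $\Log(-1)=0$. We put
\[
D(z):=z^p+(1-z)^p
\]
and let $B$ be the set of roots of $D$. These roots are simple, lie in $\QQ(\mu_{2p})$, and are not real. They satisfy $|b|_p>1$ because $D\equiv1\pmod p$.

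\begin{theorem}\label{T:key}
There is a series $\Gamma$ in $e_0,e_1$ with degree $0$ part $1$, whose coefficients in degree $n$ lie in $\fh_n^0$ and involve only letters from $\{0\}\cup B$, with the following property. For both $v=p$ and $v=\infty$, the series $\Gamma_v:=I(\Gamma)_v$ satisfies
\begin{equation}\label{E:key}
\Phi_v(e_0,e_1)=\Gamma_v\cdot\Phi_v\bigl(pe_0,\ p\,\Gamma_v^{-1}e_1\Gamma_v\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Let $\phi:=z^p/D$, so that $1-\phi=(1-z)^p/D$. The map $\phi$ is an increasing bijection of $[0,1]$. Since $D(0)=D(1)=1$, its leading coefficients at both end points are $1$. By (T2), $\Phi_v$ is the transport from $0$ to $1$ of
\[
\phi^*\Omega_{\{0,1\}}=\frac{pe_0\,dz}{z}+\frac{pe_1\,dz}{z-1}-\sum_{b\in B}\frac{(e_0+e_1)\,dz}{z-b}.
\]
We apply Proposition~\ref{P:complex} with $S''=B$, and we substitute $pe_0$, $pe_1$, $-(e_0+e_1)$ for $e_0$, $e_1$, $e_b$. Then (T3) gives \eqref{E:key}.
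\end{proof}

\begin{remark}
Furusho \cite[Thm.~2.8]{F07} proved an identity of this shape between $\Phi_p$ and Deligne's $p$-adic associator. The point of Theorem~\ref{T:key} is that the coefficients of $\Gamma$ are finite combinations of convergent series, and that the same $\Gamma$ works at infinity.
\end{remark}

\subsection{Proof of Theorem~\ref{T:mzv}}
In degree $n\ge1$, identity \eqref{E:key} expresses $1-p^n$ times a coefficient of $\Phi_v$ as a polynomial in the coefficients of $\Gamma_v$ and the lower coefficients of $\Phi_v$. This polynomial has rational coefficients, is homogeneous of weight $n$, and does not depend on $v$. By induction and \eqref{E:zetap}, there is one element $Z\in\fh^0_n$, with letters in $\{0\}\cup B$, such that
\[
I(Z)_\infty=\zeta(\bk),\qquad I(Z)_p=\zeta_p(\bk).
\]

It remains to make the series converge in $\CC$. Let $m>p$ be an integer prime to $p$, and put $\lambda:=m/(m+p)$. We subdivide $[0,1]$ by $t_0:=0$ and $t_j:=\lambda^{J-j}$ for $1\le j\le J$. For each word $w$ occurring in $Z$, (T1) gives at both places
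\[
I(0;w;1)=\sum_{w=w_0\cdots w_{J-1}}\ \prod_{j=0}^{J-1}I(t_j;w_j;t_{j+1}).
\]
By (T2), the $j$-th factor equals $I(0;w_j';1)$, where $w_j'$ is obtained from $w_j$ by $s\mapsto(s-t_j)/(t_{j+1}-t_j)$. No correction at $0$ is needed, because $w_0$ does not begin with $0$.

The letter $0$ stays $0$ for $j=0$ and becomes $-m/p$ for $j\ge1$. The latter has absolute value greater than $1$ at both places. The images of $b\in B$ have $p$-adic absolute value at least $|b|_p>1$. Their complex absolute value exceeds $1$ once all steps $t_{j+1}-t_j$ are smaller than $\min_b|\mathrm{Im}\,b|$. We achieve this by taking first $m$ and then $J$ large. Expanding the products by shuffles gives the required combination. \qed

\subsection{Proof of Theorem~\ref{T:conv}}
The space $\cL_1$ is spanned by the $\Log\alpha$ with $\alpha\in\oQ^\times$. Some $\alpha^ip^j$ with $i>0$ lies in the residue disc of $1$, so $\cL_1=\cC_1$. Let $n\ge2$, and assume that $\cL_m=\cC_m$ for all $m<n$. By \eqref{E:prod},
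\begin{equation}\label{E:products}
\cL_m\cL_{n-m}\subset\cC_n\qquad(0<m<n).
\end{equation}

Let $\omega=(\omega_1,\dots,\omega_n)$ be a tuple of $\QQ$-linear combinations of the forms $dz/(z-s)$, $s\in\oQ$. For $x,y\in\PP^1(\oQ)$, let $[x;\omega;y]$ be the class of its iterated integral in $\cL_n/\cC_n$. We claim the following.
\begin{enumerate}
\item[(a)] $[x;\omega;y]+[y;\omega;y']=[x;\omega;y']$.
\item[(b)] $[x;\phi^*\omega;y]=[\phi(x);\omega;\phi(y)]$ for every nonconstant $\phi\in\oQ(z)$.
\item[(c)] Let $U\subset\PP^1(\CC_p)$ be a disc containing neither $x$ nor $y$, and let $u\in U$ be algebraic. Let $\omega'$ be obtained from $\omega$ by moving all poles in $U$ to $u$, together with their residues. Then $[x;\omega;y]=[x;\omega';y]$.
\end{enumerate}

Claims (a) and (b) follow from (T1) and (T2), since the remaining terms lie in $\cC_n$ by \eqref{E:products}. In (c) we may assume $x\neq y$. By (b), a M\"obius transformation reduces us to the case where $u=\infty$, where $x$, $y$ and the poles outside $U$ lie in the closed unit disc, and where the poles in $U$ lie outside it. Then $\omega'$ is obtained by replacing each $dz/(z-b)$ with $|b|_p>1$ by zero. If there is such a pole, Theorem~\ref{T:gauge} and (T3) give
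\[
T_{\Omega_S}(x,y)=\Theta(y)\cdot T_{\Omega_{S'}}(x,y)\big|_{e_a\mapsto\Theta(a)^{-1}e_a\Theta(a)}\cdot\Theta(x)^{-1}.
\]
In degree $n$, each term that involves a part of $\Theta$ of positive degree lies in some $\cL_m\cC_{n-m}$ with $m<n$, and hence in $\cC_n$. So $T_{\Omega_S}(x,y)$ and $T_{\Omega_{S'}}(x,y)$ agree modulo $\cC_n$ in degree $n$. This is (c).

We now show that every class vanishes. By (a) and (b) it suffices to treat
\[
[\omega]=[s_1,\dots,s_n]:=[0;\omega;\infty],\qquad\omega_i=dz/(z-s_i).
\]
We use induction on the number $\nu$ of distinct nonzero values among the $|s_i|_p$.

Suppose that $\nu\le1$. After scaling, each $s_i$ is $0$ or a unit. The residue disc of a unit avoids $0$ and $\infty$. So by (c), the class depends only on the reductions of the $s_i$. Choose a power $q>1$ of $p$ such that $s_i^q$ and $s_i$ have the same reduction for all $i$. Applying (b) to $\phi=z^q$, we obtain
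\[
[s_1,\dots,s_n]=[s_1^q,\dots,s_n^q]=\sum_{\eta_1,\dots,\eta_n\in\mu_q}[\eta_1s_1,\dots,\eta_ns_n]=q^n[s_1,\dots,s_n].
\]
Hence the class is zero.

Suppose that $\nu\ge2$. Choose $t\in\oQ$ with $|t|_p$ strictly between the two smallest nonzero values of the $|s_i|_p$. We obtain $\omega'$ from $\omega$ by moving the poles with $|s|_p>|t|_p$ to $\infty$, we obtain $\omega''$ by moving those with $|s|_p<|t|_p$ to $0$, and we obtain $\omega'''$ by doing both. By (c),
\begin{align*}
[0;\omega;t]&=[0;\omega';t], & [0;\omega''';t]&=[0;\omega'';t],\\
[t;\omega;\infty]&=[t;\omega'';\infty], & [t;\omega''';\infty]&=[t;\omega';\infty].
\end{align*}
Adding these and using (a), we get $[\omega]+[\omega''']=[\omega']+[\omega'']$. The three primed classes vanish by induction on $\nu$. So $[\omega]=0$. \qed

\section{Main theorem and proof}\label{Sec:main}

In this section we enlarge $K$ whenever convenient.

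\subsection{Algebraic integrands}
Since $|1/j|_p\le j$, the form $\int$ extends termwise to overconvergent series in the $x_i$ and $y_j^{\pm1}$, and the variables may be integrated in any order. In particular, the sum in Definition~\ref{D:P} converges. The set $\bP$ is a $\oQ$-algebra: one uses a common denominator for sums and separate variables for products.

\begin{lemma}\label{L:hensel}
Let $A$ be a flat $V$-algebra of finite type, and let $h\in A^h$. There are polynomials $Q,P_1,\dots,P_m\in A[Y_1,\dots,Y_m]$ such that the image of $h$ in $\widehat A$ is $Q(\xi)$, where $\xi\in\widehat A^m$ is the unique solution of $\xi=\pi P(\xi)$. This image is the constant term, with respect to the $Y_i$, of
\begin{equation}\label{E:Good}
\frac{Q(Y)\,\det(1-\pi\,\partial P/\partial Y)}{\prod_{i}\bigl(1-\pi P_i(Y)/Y_i\bigr)} .
\end{equation}
In particular it lies in $A^\dagger$. If $A=V[x_1,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}]$, then $\int h\in\bP$.
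\end{lemma}

\begin{proof}
The element $h$ comes from an \'etale $A$-algebra with the same reduction as $A$. We present this algebra as $A[Y_1,\dots,Y_m]/(F_1,\dots,F_m)$ with invertible Jacobian determinant. Write the image of $Y$ in $\widehat A^m$ as $u+\pi\xi$, with $u\in A^m$ and $\xi\in\pi\widehat A^m$. Then $F(u)\in\pi^2A^m$, and the Jacobian matrix $J$ at $u$ is invertible modulo $\pi$. Taylor's formula gives
\[0=F(u)+\pi J\xi+\pi^2F'(\xi)\]
for some $F'\in A[Y]^m$. We divide by $\pi$ and multiply by a matrix over $A$ that inverts $J$ modulo $\pi$. The result has the form $\xi=\pi P(\xi)$.

Formula \eqref{E:Good} is Good's form of Lagrange inversion \cite{Go60}, which is an identity of formal power series in $\pi$. The coefficient of $\pi^j$ has degree $O(j)$ in generators of $A$, so the sum lies in $A^\dagger$. For the last assertion, we regard the $Y_i$ as additional variables $y_j$.
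\end{proof}

We shall use the following facts. A point of a smooth affine $V$-scheme with values in $A/\pi$ lifts to a point with values in $A^h$ \cite{El73}. If $A$ is finite over $C$, then $A^h=A\otimes_CC^h$ and $A^\dagger=A\otimes_CC^\dagger$. Rigid cohomology is functorial in the special fibre. It agrees with crystalline cohomology for smooth proper varieties and with the de Rham cohomology of $A^\dagger[1/p]$ for smooth affine ones \cite{Be97}. These identifications are compatible with the natural maps from the de Rham cohomology of the generic fibre.

\subsection{Algebraic cycles}

\begin{proposition}\label{P:cycles}
The numbers of the family {\rm(I)} lie in $\bP$.
\end{proposition}

\begin{proof}
We may assume that $Y$ has geometrically connected fibres of dimension $n\ge1$. Lifting a homogeneous system of parameters of one large degree from $Y_k$, we obtain a finite surjective map $Y\to\PP^n_V$.

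We use Jouanolou's device \cite{Jo73}. The scheme of idempotent matrices of a given size and rank is smooth and affine, and it is a torsor under a vector bundle over a Grassmannian. Let $J_n\to\PP^n$ be the case of rank one, and put
\[X=\Spec A:=Y\times_{\PP^n}J_n.\]
Then $X$ is smooth over $V$ and finite over $J_n$. The map $X\to Y$ induces isomorphisms in de Rham and rigid cohomology. We call a differential form on $X$ \emph{henselian} if its coefficients lie in $A^h[1/p]$.

\emph{Step 1. Every cycle class on $Y_k$ is represented on $X$ by a closed henselian form.}
The rational Chow ring of $Y_k$ is generated by Chern classes of globally generated vector bundles. So it suffices to treat $\psi^*c$, where $\psi$ maps $Y_k$ to a Grassmannian and $c$ is a universal Chern class. As $X_k$ is affine, the induced map from $X_k$ to the Grassmannian lifts to the scheme of idempotents. It then lifts to a map from $\Spec A^h$ to that scheme. There $c$ is represented by a closed algebraic form over $K$, and we pull this form back.

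\emph{Step 2. A trace functional.}
The surface $J_1$ is given by $\beta\gamma=x(1-x)$. We define
\[
\iota\colon\mathbb A^1\times\mathbb G_m\to J_1,\qquad\beta=(1-x)/y,\quad\gamma=xy.
\]
For an overconvergent $2n$-form $\eta$ on $J_1^n$, write its pull-back under $\iota^n$ as $h\bigwedge_i(dx_i\wedge dy_i/y_i)$, and put $\tau_0(\eta):=\int h$.

The functional $\tau_0$ kills exact forms. Indeed, the terms $y_i\partial/\partial y_i$ have no constant term, and the terms $\partial/\partial x_i$ give integrals over the faces $x_i=0$ and $x_i=1$. On these faces $\iota$ is polynomial in $y_i^{-1}$ and in $y_i$, respectively. So the restricted form has no residue in $y_i$. Moreover $\tau_0\neq0$, because the regular form $dx\wedge d\gamma/\gamma$ on $J_1$ pulls back to $dx\wedge dy/y$.

Multiplication of linear forms is a finite surjective map $(\PP^1)^n\to\PP^n$. As $J_1^n$ is affine, it lifts to a map $\sigma\colon J_1^n\to J_n$, and $\sigma^*$ is an isomorphism on the one-dimensional spaces $H^{2n}_{\dR}$. The trace of forms along $X_K\to J_{n,K}$ is linear over the forms on $J_{n,K}$ and commutes with $d$. By the facts recalled above, it extends to henselian forms and to overconvergent forms. We put
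\[
\tau:=\tau_0\circ\sigma^*\circ\Tr\colon\ H^{2n}_{\dR}(Y_K/K)\otimes\widehat K\longrightarrow\widehat K .
\]
This map is nonzero, since the trace of a pull-back is multiplication by the degree. It sends $H^{2n}_{\dR}(Y_K/K)$ to $K$, since algebraic forms give Laurent polynomial integrands. By Lemma~\ref{L:hensel}, it sends the class of a henselian form to $\bP$.

\emph{Step 3. Conclusion.}
By Poincar\'e duality, the coordinates of a cycle class $\alpha$ are the numbers $\tau(\alpha\cup\omega)$, where $\omega$ runs over a $K$-basis of $H^*_{\dR}(Y_K/K)$. By Step~1, each $\alpha\cup\omega$ is represented by a henselian form. So these numbers lie in $\bP$.
\end{proof}

\subsection{Iterated Coleman integrals}
Let $y_0$ be one more variable of type $y$. Let $\bP\{y_0\}$ be the set of Laurent series obtained by integrating a fraction as in Definition~\ref{D:P} over all variables except $y_0$. It is a $\bP$-algebra, and it contains the image of $V[y_0^{\pm1}]^h$ by Lemma~\ref{L:hensel}.

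Let $\cF$ be the set of Laurent series $h=\sum h_jt^j$ over $\CC_p$ with the following property. For some $r<1$, the series converges on $r<|t|_p<1$, and $h(cy_0)\in\bP\{y_0\}$ for every algebraic $c$ in this annulus. Then $\cF$ is a $\bP$-algebra containing $t^{\pm1}$.

\begin{lemma}\label{L:F}
If $h\in\cF$, then $h_0\in\bP$ and $\sum_{j\ne0}h_jt^j/j\in\cF$.
\end{lemma}

\begin{proof}
The first assertion follows by integrating over $y_0$. Given $c$, choose an algebraic $c'$ with $|c|_p<|c'|_p<1$. Let $x,y$ be new variables and put $u:=cy_0/(c'y)$. Integrating over $x$ and $y$, we get
\[
\int h(c'y)\,\frac{u}{1-xu}=\sum_{j\ge1}\frac{h_j(cy_0)^j}{j}.
\]
The terms with $j<0$ are obtained, up to sign, from $r<|c'|_p<|c|_p$ and $u:=c'y/(cy_0)$.
\end{proof}

Now let $X=\Spec A$ be as in (II), with geometrically connected fibres. Let $\overline X$ be the projective curve, and let $\infty_0,\dots,\infty_m$ be the removed sections. Let $\mathcal O_i$ be the local ring of $\overline X$ at the closed point of $\infty_i$, and let $t_i\in\mathcal O_i$ be an equation of $\infty_i$. An overconvergent function on $X$ over $\CC_p$ has a Laurent expansion on an annulus $r<|t_i|_p<1$ for each $i$. We let $\cA$ be the $\bP$-algebra of those functions whose expansions all lie in $\cF$. We let $\cA^1$ be the module of overconvergent one-forms whose expansions lie in $\cF\,dt_i$.

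\begin{lemma}\label{L:A}
Let $\omega_1,\dots,\omega_d$ be regular forms giving a basis of $H^1_{\dR}(X_K/K)$.
\begin{enumerate}
\item The image of $A^h$ lies in $\cA$, and each $\omega_j$ lies in $\cA^1$.
\item If $h\in\cA$ and $x\in X(V)$, then $h(x)\in\bP$.
\item Every $\eta\in\cA^1$ has the form $\sum_jc_j\omega_j+dh$ with $c_j\in\bP$ and $h\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c\in\oQ$ with $0<|c|_p<1$. Let $V'$ be the valuation ring of $K(c)$, with uniformizer $\pi'$, and put $R:=V'[y_0^{\pm1}]^h$. As $t_i$ is an \'etale coordinate, the substitution $t_i=cy_0$ maps $\mathcal O_i$ into $R$. So the expansions of all elements of $\mathcal O_i[1/t_i,1/p]$ lie in $\cF$. This covers all algebraic functions and forms with no pole in the punctured residue disc.

Now write $h\in A^h$ as in Lemma~\ref{L:hensel}. Let $\mu$ bound the pole orders of the coefficients of $P$. The iteration $\xi\mapsto\pi P(\xi)$, started at $0$, also converges on the part of the residue disc where $|t_i|_p^\mu>|\pi|_p$. For $c$ in this annulus, the coefficients of $\pi P$ are mapped into $\pi'R$. By Hensel's lemma the limit lies in $R$. Hence $h\in\cA$.

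(2) We use the residue theorem for wide open spaces \cite{Co89}. Let $\kappa$ be an algebraic form whose only poles are simple poles at $x$ and $\infty_0$, with residue $1$ at $x$. Then $h(x)=-\sum_i\Res_{\infty_i}(h\kappa)$, which lies in $\bP$ by Lemma~\ref{L:F}.

(3) The residues of $\eta$ lie in $\bP$ and have sum zero. After subtracting a $\bP$-linear combination of algebraic forms of the third kind, we may assume that they all vanish. Overconvergent and algebraic de Rham cohomology of $X$ agree, so the class of $\eta$ lies in $H^1_{\dR}(\overline X_K)\otimes\CC_p$. Its cup product with an algebraic form $\omega$ of the second kind, regular on $X_K$, is
\[\pm\sum_i\Res_{\infty_i}(f_i\,\eta),\]
where $f_i\in\cF$ is a local primitive of $\omega$. Indeed, this formula is classical for algebraic $\eta$, and it gives zero for exact $\eta$ by the residue theorem. The sum lies in $\bP$ by Lemma~\ref{L:F}. As the cup product is perfect and defined over $K$, the class of $\eta$ has coordinates in $\bP$.

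We are reduced to $\eta=dh$. By Lemma~\ref{L:F}, the expansion of $h$ at $\infty_i$ is the sum of an element of $\cF$ and a constant $a_i\in\CC_p$. We normalize $h$ by $a_0=0$. For $i\neq0$, let $\kappa_i$ be an algebraic form whose only poles are simple poles at $\infty_i$ and $\infty_0$. The residue theorem for $h\kappa_i$ gives $a_i\in\bP$. So $h\in\cA$.
\end{proof}

\begin{proposition}\label{P:Coleman}
The numbers of the family {\rm(II)} lie in $\bP$.
\end{proposition}

\begin{proof}
First let $x,x'$ be algebraic points in one residue disc of $X$. Let $t$ be an \'etale coordinate vanishing at $x$. The substitution $t=t(x')s$ turns each form into an element of $V[s]^h[1/p]\,ds$. The substitution $s_i=x_ix_{i+1}\cdots x_n$ turns an iterated integral from $x$ to $x'$ into an integral over the cube. So it lies in $\bP$ by Lemma~\ref{L:hensel}.

In general, integration by parts reduces us to the coefficients of $T_\Omega(x,y)$ for $\Omega:=\sum_je_j\omega_j$. We follow the usual computation by Frobenius equivariance (cf.~\cite{Ba13}). Put $q:=\#k$, and lift the $q$-power Frobenius to a $V$-homomorphism $\phi\colon A\to A^h$. Coleman's transport satisfies (T1)--(T3) for overconvergent forms, gauge transformations and maps \cite{Bes02}.

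By Lemma~\ref{L:A}(1), the coefficients of $\phi^*\Omega$ lie in $\cA^1$. We solve $d\Theta=(\phi^*\Omega)\Theta-\Theta\widetilde\Omega$ for $\Theta=1+\Theta_1+\cdots$ and $\widetilde\Omega=\sum_j\tilde e_j\omega_j$, where the $\tilde e_j$ are constant series. In degree $n$ this equation reads
\[
d\Theta_n+\widetilde\Omega_n=(\phi^*\Omega)\Theta_{n-1}-\sum_{0<i<n}\Theta_i\widetilde\Omega_{n-i}.
\]
By Lemma~\ref{L:A}(3) there is a solution with $\Theta$ over $\cA$ and the $\tilde e_j$ over $\bP$. Now
\[
T_\Omega(y,\phi(y))\,T_\Omega(x,y)\,T_\Omega(x,\phi(x))^{-1}=\Theta(y)\,T_{\widetilde\Omega}(x,y)\,\Theta(x)^{-1}.
\]
The points $\phi(x)$ and $\phi(y)$ have coordinates in $V^h\subset\oQ$, and they lie in the residue discs of $x$ and $y$. So the four outer factors have coefficients in $\bP$, by the first paragraph and Lemma~\ref{L:A}(2).

Let $T_n$ be the vector of coefficients of $T_\Omega(x,y)$ in degree $n$. Let $\mathsf F$ be the matrix of the linear parts of the $\tilde e_j$. Up to transposition it is the matrix of $\phi^*$ on $H^1$, and its entries lie in $\bP$. By induction on $n$, the vector $(1-\mathsf F^{\otimes n})T_n$ has entries in $\bP$. The eigenvalues of $\mathsf F$ are algebraic numbers of complex absolute value $q^{1/2}$ or $q$. Hence $\det(1-\mathsf F^{\otimes n})\in\oQ^\times$, and Cramer's rule shows that $T_n$ has entries in $\bP$.
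\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
The families (I) and (II) are covered by Propositions~\ref{P:cycles} and~\ref{P:Coleman}. For (III), Theorem~\ref{T:conv} reduces us to a series \eqref{E:L} of weight $n$ with all $|c_i|_p<1$. Divide $x_1,\dots,x_n$ into consecutive blocks of sizes $k_1,\dots,k_r$. Let $X_i$ be the product of the variables in the blocks $i,\dots,r$. Then
\[
L(\bk;\bc)=\int\frac1{X_1}\prod_{i=1}^r\frac{c_iX_i}{1-c_iX_i}\ \in\ \bP,
\]
as the factor $1/X_1$ cancels. This proves (1).

For (2), let $\xi=\int g/(1-f)$. We may replace $(f,g)$ by $(f^m,\,g(1+f+\cdots+f^{m-1}))$, so we may assume that $\|f\|\le1/R$. We put
\[
F(t):=\sum_{j\ge0}t^j\int gf^j=\int\frac{g}{1-tf}.
\]
The degree of $gf^j$ is $O(j)$. So the $j$-th coefficient of $F$ has $p$-adic absolute value $O(j^aR^{-j})$. Thus the radius of convergence is at least $R$, and $F(1)=\xi$.

The conjugates of the coefficients grow at most exponentially. For a suitable integer $C$, the number $C^{j+1}\operatorname{lcm}(1,\dots,C(j+1))^a$ is a common denominator of the first $j+1$ coefficients, and it also grows at most exponentially. Finally, after multiplying $t$ and $g$ by monomials in the $y_j$, the integrand becomes a rational power series. One obtains $F$ from it by taking primitives in the $x_i$, putting $x_i=1$, and extracting diagonals. These operations preserve $D$-finiteness \cite{Li89}. So $F$ is a $G$-function. \qed

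\subsection{An example}
We carry out the recursion of Theorem~\ref{T:key} in weight two. Put $\lambda_b:=\log(1-1/b)$ for $b\in B$. At both places $\sum_b\lambda_b=\log D(1)=0$, so $\Gamma_v$ has no term of degree one. By \eqref{E:Schl}, the part of $E_b$ of degree two is
\[p\,[e_0,e_1]\bigl(\log(1-\ep/b)-\lambda_b\bigr).\]
By \eqref{E:Theta}, the part of $\Gamma_v$ of degree two is $-\frac p2[e_0,e_1]\sum_b\lambda_b^2$. The coefficient of $e_0e_1$ in \eqref{E:key} now shows that $\zeta(2)$ and $\zeta_p(2)$ are the complex and $p$-adic values of
\[
-\frac{p}{2(p^2-1)}\sum_{b\in B}\lambda_b^2 .
\]
Each $1-1/b$ is a root of unity. In $\CC_p$ all $\lambda_b$ vanish, and we recover $\zeta_p(2)=0$. In $\CC$ the $\lambda_b$ are the numbers $2\pi ij/p$ with $0<|j|<p/2$ when $p$ is odd, and $\pm\pi i/2$ when $p=2$. Here $\pi$ is the usual real number. In both cases the displayed expression equals $\pi^2/6$.

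\subsection{A conjecture}
It is conjectured that $p$-adic MZV's satisfy all algebraic relations over $\QQ$ that hold among the real MZV's (see \cite[Sec.~1.1]{CCM22}). By Theorem~\ref{T:mzv} and the shuffle product, this would follow from the next statement, which involves only convergent series.

\begin{conjecture}
Consider a finite $\QQ$-linear combination of $1$ and of series \eqref{E:L}, all of whose arguments satisfy $|c|_\infty<1$ and $|c|_p<1$. If its sum in $\CC$ is zero, then its sum in $\CC_p$ is zero.
\end{conjecture}

The opposite implication fails, as the case $\bk=(2)$ of Theorem~\ref{T:mzv} shows.

\end{document}
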